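\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}

\title[Quantum chaos with polynomially many random couplings]{Eigenstate thermalization and Wigner--Dyson statistics\\ with polynomially many random couplings}
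\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hamiltonian $H=H_0+\lambda W$ on $n$ qubits, where $H_0$ is arbitrary and $W$ is a sum of polynomially many random Pauli strings with slowly decreasing coefficients. The matrix has size $N=2^n$ but depends on only $(\log N)^{O(1)}$ random bits. We prove that all its bulk eigenvectors are delocalized and satisfy the eigenstate thermalization hypothesis with the optimal error $2^{-n/2}$, up to a power of $n$. We also prove that its eigenvalue statistics at a fixed bulk energy converge to the sine process. The same method establishes a quantum avalanche: in a chain with exponentially decaying interactions and polynomially many terms, a bath of $O(\log n)$ qubits thermalizes all the other spins.
\end{abstract}

\maketitle

\section{Introduction}

A generic interacting quantum system is expected to resemble a random matrix in two ways. Its energy levels should follow the statistics proposed by Wigner \cite{Wigner}. Its eigenvectors should obey the \emph{eigenstate thermalization hypothesis} (ETH) of Deutsch and Srednicki \cite{Deutsch,Srednicki}: in the energy basis, an observable is a slowly varying diagonal matrix, up to entries that are exponentially small in the number of particles. Both statements are theorems for Wigner matrices \cite{EPRSY,TaoVu,CES}. However, a Wigner matrix on $n$ qubits has $4^n$ independent parameters, while a physical Hamiltonian has polynomially many. The basic question is whether so little randomness can produce random matrix behaviour on the scale of the level spacing, which is about $2^{-n}$.

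A standard step from Wigner matrices towards physical systems is the Rosenzweig--Porter model \cite{RP},
\begin{equation}\label{eq:H}
H=H_0+\lambda W ,
\end{equation}
with a deterministic Hamiltonian $H_0$ and a random perturbation $W$. Following work of von Soosten and Warzel \cite{vSW} and of Benigni \cite{Benigni}, Cipolloni, Erd\H{o}s and Henheik \cite{CEH} recently proved local laws and ETH for \eqref{eq:H} with no assumption on the structure of $H_0$. Their $H_0$ may thus be any spin chain, but their $W$ is still a full Wigner matrix.

In this paper we keep $H_0$ arbitrary and reduce the randomness exponentially. We take
\begin{equation}\label{eq:W}
W=\sum_{i=1}^L J_iP_i ,
\end{equation}
where the $P_i$ are independent random Pauli strings, $L$ is a power of $n$, and the coefficients $J_i$ form, for example, a slowly decreasing geometric sequence.

Sums of polynomially many random many-body terms have mainly been understood on coarse energy scales. The limiting density of states is known for random spin chains \cite{KLW}, quantum spin glasses \cite{ES} and the SYK model \cite{FTW}. Chen, Dalzell, Berta, Brand\~ao and Tropp \cite{CDBBT} studied \eqref{eq:W} with equal coefficients and compared it with the GUE. The universality principle of Brailovskaya and van Handel \cite{BvH} covers general sums of independent matrices. For polynomial $L$, these comparisons resolve energy windows of width $n^{-O(1)}$, which contain exponentially many levels. We are not aware of an earlier proof of Wigner--Dyson statistics, or of ETH with the optimal error, for a sum of polynomially many random Pauli strings.

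Our main results are ETH for all bulk eigenvectors, Theorem~\ref{thm:ETH}, and convergence to the sine process, Theorem~\ref{thm:sine}. They come with a local law and delocalization, Theorem~\ref{thm:LL}. Decreasing coefficients arise naturally when interactions decay with their range. In Theorem~\ref{thm:aval} we treat such a chain and prove an instance of the avalanche predicted by De Roeck and Huveneers \cite{DRH}. The decrease of the coefficients is essential to our proof. For equal coefficients and polynomial $L$ the problem remains open.

The proof adds the terms of \eqref{eq:W} one at a time and lowers the spectral resolution $\tau$ along with the variance still to come. This is a discrete version of the characteristic flow \cite{Pastur,vSW,CEH}. Geometric sequences of Gaussian perturbations were treated by characteristics in \cite{vSW2}. The obstacle here is that a single term has norm $J\approx\sqrt\tau\,n^{-C}$, which is exponentially larger than $\tau$. The resolvent therefore cannot be expanded in operator norm.

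The main new idea is that \emph{ETH at one scale makes the next terms perturbative}. We use ETH in the operator form considered by Dymarsky \cite{Dymarsky}: an observable compressed to an energy window of width $\tau$ is a scalar, up to an error of norm about $\sqrt\tau$. If this holds for all $4^n$ Pauli strings, then the next term acts on the window as an energy shift plus a perturbation of size $J\sqrt\tau\ll\tau$. Only its first two moments then matter, and these agree with those of the GUE. The GUE flow in turn preserves the operator form of ETH. We show this by a closed inequality for Schatten norms of order up to $2n$. The induction loses less than a factor of two over all scales. Subtracting the scalar is the regularization of observables used in \cite{CES,CEH}.

\subsection*{Notations}
Throughout, $N=2^n$ and $n$ is large. The normalized trace of a matrix $A$ is $\av A$, its operator norm is $\|A\|$, and $|A|=(A^*A)^{1/2}$. Constants $c,C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on the fixed parameters $K$ and $\alpha$ below, and on the test function in Section~\ref{sec:sine}. They never depend on $H_0$ or $\lambda$.

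\section{Main results}\label{sec:main}

Let $\mathcal P_n$ be the set of signed Pauli strings $\pm\sigma_1\otimes\dots\otimes\sigma_n$, where each factor is the identity or one of the three Pauli matrices. The unsigned strings are an orthonormal basis for the inner product $\av{A^*B}$. A uniform element $P\in\mathcal P_n$ is symmetrically distributed and satisfies
\begin{equation}\label{eq:design}
\E\, PUP=\av U\mathbf 1,\qquad \E|\av{UP}|^2=N^{-2}\av{|U|^2}\le N^{-1}\av{|U|}^2
\end{equation}
for every matrix $U$. We consider \eqref{eq:H}--\eqref{eq:W} with an arbitrary deterministic Hermitian $H_0$, an arbitrary $\lambda>0$, and independent uniform $P_i\in\mathcal P_n$.

\begin{assumption}[Couplings]\label{ass}
The $J_i>0$ are deterministic, $\sum_iJ_i^2=1$ and $L\le N^2$. For a parameter $m\ge1$,
\begin{equation}\label{eq:J}
J_i^2\le\frac1m\Big(t_i+\frac1N\Big)\quad\text{for all }i,\qquad\text{where}\quad t_i:=\sum_{l>i}J_l^2 .
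\end{equation}
\end{assumption}

We will take $m=n^C$. The main example is
\[
J_i^2\ \propto\ (1+1/m)^{-i},\qquad L=m(n+1),
\]
which has polynomially many terms. Another is given by $10mn$ independent couplings whose logarithms are uniform on $[-\log N,0]$. After ordering and normalization, they satisfy \eqref{eq:J} with probability tending to one. Equal couplings satisfy \eqref{eq:J} only when $L\ge mN$.

Write $G(z)=(H-z)^{-1}$, and let $\lambda_j,\bm u_j$ be the eigenvalues and orthonormal eigenvectors of $H$. For $\Im z>0$, let $M(z)$ be the unique solution of the matrix Dyson equation
\begin{equation}\label{eq:MDE}
M=\big(H_0-z-\lambda^2\av M\big)^{-1},\qquad \Im M>0 .
\end{equation}
The function $\av M$ extends continuously to the real axis, and $\rho(E):=\pi^{-1}\Im\av{M(E)}$ is a probability density \cite{Pastur,Biane}. For fixed $K\ge1$ we define the \emph{bulk} by
\[
\mathcal I:=\{E\in\mathbb R:\ \lambda\rho(E)\ge n^{-K}\}.
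\]
Its complement has $\rho$-measure at most $n^{-K}(4+2\|H_0\|/\lambda)$. So if $\|H_0\|$ and $1/\lambda$ are polynomial in $n$, as for a weakly perturbed spin system, the bulk carries almost all of the density once $K$ is large.

\subsection{Single resolvent local law}

\begin{theorem}[Local law and delocalization]\label{thm:LL}
For every $K$ there is $C$ such that the following holds under Assumption~\ref{ass} with $m\ge n^C$. Let $\bm x$ be a deterministic unit vector. With probability at least $1-e^{-n^2}$,
\begin{equation}\label{eq:LL}
\lambda\,\big|\av{\bm x,(G(E+\ii\eta)-M(E))\bm x}\big|\le n^{-2K}\qquad\text{for all }E\in\mathcal I,\quad \frac{n^C}{N}\le\frac\eta\lambda\le n^{-C},
\end{equation}
and $|\av{\bm x,\bm u_j}|^2\le n^C/N$ whenever $\lambda_j\in\mathcal I$.
\end{theorem}

\subsection{Eigenstate Thermalization Hypothesis}
Put $\Gamma(E):=\Im M(E)/\av{\Im M(E)}$. This is the microcanonical state of $H_0$, with Lorentzian broadening.

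\begin{theorem}[Eigenstate Thermalization Hypothesis]\label{thm:ETH}
For every $K$ there is $C$ such that the following holds under Assumption~\ref{ass} with $m\ge n^C$. Let $A$ be deterministic and Hermitian with $\|A\|\le1$. With probability at least $1-e^{-n^2}$, for all $\lambda_j,\lambda_k\in\mathcal I$,
\begin{align}
|\av{\bm u_j,A\bm u_k}|&\le \frac{n^C}{\sqrt N}\qquad(j\ne k),\label{eq:ETH1}\\
|\av{\bm u_j,A\bm u_j}-\av{\bm u_k,A\bm u_k}|&\le n^C\Big(\frac{|\lambda_j-\lambda_k|}{\lambda}+\frac1N\Big)^{1/2},\label{eq:ETH2}\\
|\av{\bm u_j,A\bm u_j}-\av{\Gamma(\lambda_j)A}|&\le n^{-K}.\label{eq:ETH3}
\end{align}
\end{theorem}

\begin{remark}
(a) The size $N^{-1/2}$ is the one dictated by the sum rule $\sum_k|\av{\bm u_j,P\bm u_k}|^2=1$ for $P\in\mathcal P_n$.

(b) By a union bound, the theorem holds for all Pauli strings at once. Take two bulk eigenvectors with $|\lambda_j-\lambda_k|\le\lambda n^{O(1)}/N$. By \eqref{eq:ETH2}, their reduced states on any $s$ qubits differ in trace norm by at most $n^{O(1)}2^{s-n/2}$. Thus ETH holds for subsystems of almost half the system.
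\end{remark}

\subsection{Wigner--Dyson statistics}

\begin{theorem}[Bulk universality]\label{thm:sine}
For every $K$ there is $C$ such that the following holds under Assumption~\ref{ass} with $m\ge n^C$. For any sequence of $H_0$, $\lambda$ and $E\in\mathcal I$, the point process
\[
\sum_j\delta_{N\rho(E)(\lambda_j-E)}
\]
converges in distribution, as $n\to\infty$, to the determinantal process with kernel $\frac{\sin\pi(x-y)}{\pi(x-y)}$.
\end{theorem}

We compare these statements with \cite{CEH}. That paper uses order $N^2$ independent random variables, and our main example uses $(\log N)^{O(1)}$ random bits. Eigenvalue universality is discussed there under additional assumptions on $H_0$, and is proved here without them. On the other hand, \cite{CEH} covers spectral edges and much smaller $\lambda$, and its local laws have optimal errors. We do not obtain those features.

\section{A further result: a quantum avalanche}\label{sec:aval}

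The avalanche theory \cite{DRH,LHDR} predicts that a small chaotic bath can thermalize a long chain of localized spins. If the coupling to the $k$-th spin is $\alpha^k$, this should happen for $\alpha>2^{-1/2}$, because each absorbed spin doubles the density of states of the bath. The argument assumes that the enlarged bath again satisfies ETH. Our induction proves this assumption for the following chain.

The first $b$ qubits form the bath. Let $Z_x$ be the third Pauli matrix at site $x$, let $|h_x|\le1$ be arbitrary fields, and set
\begin{equation}\label{eq:chain}
H=\sum_{x=b+1}^nh_xZ_x+\lambda\,c_\alpha\sum_{k=0}^{k_*}\frac{\alpha^k}{\sqrt m}\sum_{i=1}^mP_{k,i}.
\end{equation}
Here the $P_{k,i}$ are independent uniform signed Pauli strings on the first $\min(n,\max(k,b))$ qubits. The integer $k_*=O(n)$ is the smallest one with $\alpha^{2k_*}\le1/N$, and $c_\alpha^{-2}=\sum_{k\le k_*}\alpha^{2k}$. For polynomial $\lambda$ and $m$, the interaction terms that touch spin $x>b$ have total norm at most $n^{O(1)}\alpha^x$.

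\begin{theorem}[Avalanche]\label{thm:aval}
Fix $\alpha\in(2^{-1/3},1)$ and $K\ge1$. There are $C,C'$ such that the following holds for $m=\lambda=\lceil n^C\rceil$ and $b=\lceil C'\log n\rceil$. Let $A$ be deterministic and Hermitian with $\|A\|\le1$. With probability at least $1-n^{-K}$, all eigenvectors of \eqref{eq:chain} with eigenvalues in $[-\lambda,\lambda]$ satisfy
\[
\max_{b<x\le n}|\av{\bm u_j,Z_x\bm u_j}|\le n^{-K},
\]
as well as \eqref{eq:ETH1}--\eqref{eq:ETH2} with $n^C$ replaced by $n^C\alpha^{-n}$. The conclusion of Theorem~\ref{thm:sine} holds for $|E|\le\lambda$, with $\rho$ the semicircle density on $[-2\lambda,2\lambda]$.
\end{theorem}

The ETH error is $n^C(\sqrt2\alpha)^{-n}$, which is exponentially small. We do not reach the predicted threshold $2^{-1/2}$. The loss comes from the supremum over energies in \eqref{eq:beta} below.

\section{Two resolvent bounds: Proof of Theorems \ref{thm:LL} and \ref{thm:ETH}}\label{sec:bounds}

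By scaling we take $\lambda=1$, and we may assume $K\ge10$. Set
\[
\kappa:=n^K,\qquad \theta:=\kappa^{-10},\qquad \tau_0:=\theta^{20},\qquad R:=\theta^{-14}.
\]
The letter $Q$ denotes a power of $n$ that may change from line to line. Its exponent depends only on $K$, and in particular not on the parameters chosen next. We choose $\eps=n^{-C_1}$ so small that each of the finitely many expressions $Q\eps$ below is at most $\theta^5$. We put $\tau_*:=\eps^{-2}/N$. Finally, $m$ is a power of $n$ with $m\ge\eps^{-3}$.

For $e\in\mathcal I$ write $\mu_e:=\av{M(e)}$ and $\varrho_e:=\Im\mu_e\ge1/\kappa$. The imaginary part of \eqref{eq:MDE} gives $\av{|M|^2}\le1$, so $|\mu_e|\le1$. Also $\|M(e)\|\le\kappa$.

\begin{lemma}[$M$-bounds]\label{lem:M}
Let $e\in\mathcal I$ and $0\le t\le\tau_0$, and let $M^t$ solve \eqref{eq:MDE} with $\lambda^2=1-t$. For $\Im z>0$ and $|z-e|\le\theta^8$,
\[
|\partial_z\av{M^t(z)}|\lesssim\kappa^2,\qquad \|M^t(z)-M(e)\|\lesssim\kappa^4\theta^8 .
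\]
\end{lemma}

\begin{proof}
Put $s=1-t$ and abbreviate $M=M^t(z)$. Then $\partial_z\av M=\av{M^2}/(1-s\av{M^2})$. Since $s\av{|M|^2}\le1$,
\[
\Re(1-s\av{M^2})\ge2s\av{(\Im M)^2}\ge2s\av{\Im M}^2 .
\]
This proves the first bound wherever $\av{\Im M}\ge1/(2\kappa)$. By uniqueness, $M^t(e+t\mu_e)=M(e)$. Continuity along the segment from $e+t\mu_e$ to $z$ then gives the first bound throughout, and $|\av M-\mu_e|\lesssim\kappa^2\theta^8$. The resolvent identity gives the second bound.
\end{proof}

Let $\mathcal E$ be a maximal $\tau_0$-separated subset of $\mathcal I$. By the lemma, $\rho\gtrsim1/\kappa$ within distance $\tau_0$ of $\mathcal I$. Hence $|\mathcal E|\le Q$.

Let $H_i:=H_0+\sum_{l\le i}J_lP_l$. By \eqref{eq:J} we can choose $O(n)$ indices $i_0<i_1<\dots$, called \emph{checkpoints}, as follows. First, $\tau_0/3\le t_{i_0}\le\tau_0$. As long as $t_{i_k}>\tau_*$ we require
\begin{equation}\label{eq:check}
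\tfrac13\le t_{i_{k+1}}/t_{i_k}\le1-c .
\end{equation}
Once $t_{i_k}\le\tau_*$, the next and final checkpoint is $L$. The spectral domains are
\[
\mathcal D_i(e):=\big\{E+\ii\varrho_e\tau:\ |E-e|\le r_i,\ \ \max(t_i/4,\tau_*)\le\tau\le\tau_0+t_i\big\},\qquad r_i:=\sqrt{\tau_0}+n^3\sqrt{t_i}.
\]
A \emph{pair} consists of $e_1,e_2\in\mathcal E$ and points $z_a=E_a+\ii\varrho_{e_a}\tau\in\mathcal D_i(e_a)$, $a=1,2$, with the same \emph{scale} $\tau$. The two points may coincide. We write $\mu_a,\varrho_a$ for $\mu_{e_a},\varrho_{e_a}$, and $G_a:=(H_i-z_a)^{-1}$. At scale $\tau$ we use the trace and Schatten norms
\[
\tr Y:=\tau^{-1}\av Y,\qquad \|Y\|_p:=(\tr|Y|^p)^{1/p}.
\]

We follow two families of at most $N^3$ matrices each. The family $\mathcal A$ consists of Hermitian contractions $A$, each with a number $R_A\ge1$, and contains all Pauli strings. The family $\mathcal B$ consists of matrices $B\ge0$ with $\av B=1$, each with target values $|\mu_{e,B}|\le\kappa$. It contains the identity, with target $\mu_e$. For the results of Section~\ref{sec:main} we take
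\[
R_A=R,\qquad \mu_{e,B}=\av{M(e)B}.
\]
For $A\in\mathcal A$ and a pair, define
\[
c_A(z_2):=\frac{\av{A\Im G_2}}{\av{\Im G_2}},\qquad \mathring A:=A-c_A(z_2),\qquad X:=\frac{\tau^{3/2}}{R_A}\,G_1\mathring AG_2 .
\]

\begin{definition}\label{def:reg}
Let $1\le\gamma\le2$. We call $H_i$ \emph{$\gamma$-regular} if, for all pairs, all $A\in\mathcal A$ and all $B\in\mathcal B$,
\begin{gather}
|\av{G_1}-\mu_1|\le\gamma\theta^4,\qquad |\av{G_1B}-\mu_{e_1,B}|\le\gamma\theta^2,\label{R1}\\
\tau|\av{G_1G_2}|\le\gamma\theta^2,\qquad |\tr X|\le\gamma\theta^2,\label{R2}\\
\tr|X|^p\le\gamma\theta\qquad(p=2,4,\dots,2n).\label{R3}
\end{gather}
\end{definition}

Condition \eqref{R1} and the Ward identity $|G_a|^2=\Im G_a/(\varrho_a\tau)$ give
\begin{equation}\label{eq:triv}
\tau\|G_a\|\le\kappa,\qquad \tau\av{|G_a|^2}=1+O(\kappa\theta^4),\qquad \|\tau^2G_1YG_2\|_p\le2\kappa^2\|Y\|\quad(1\le p\le\infty).
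\end{equation}
The last bound is immediate for $p=1$ and $p=\infty$, and follows in between by interpolation. In particular, given \eqref{R1},
\begin{equation}\label{eq:auto}
\text{the conditions on $X$ hold automatically if }R_A\ge\theta^{-3}\tau^{-1/2}.
\end{equation}
For smaller $R_A$ they contain ETH. Indeed, \eqref{R3} with $p=2n$ gives $\|X\|^{2n}\le2\theta\tau N\le2^n$, so
\begin{equation}\label{eq:op}
\|G_1\mathring AG_2\|\le2R_A\tau^{-3/2}.
\end{equation}

\begin{theorem}[Two resolvent bounds]\label{thm:reg}
With probability at least $1-e^{-n^2}$, the matrix $H_i$ is $2$-regular at every checkpoint.
\end{theorem}

The proof is given in Section~\ref{sec:induction}.

\begin{proof}[Proof of Theorems \ref{thm:LL} and \ref{thm:ETH}]
Apply Theorem~\ref{thm:reg} at the checkpoint $L$ with $\mathcal A=\mathcal P_n\cup\{A\}$ and
\[
\mathcal B=\{\mathbf 1,\ N\bm x\bm x^*,\ (2+A)/\av{2+A}\}.
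\]
Each $E\in\mathcal I$ is within $\tau_0$ of some $e\in\mathcal E$. So \eqref{R1} and Lemma~\ref{lem:M} give \eqref{eq:LL} for $\tau_*\le\eta\le\tau_0/\kappa$. Delocalization follows from $|\av{\bm x,\bm u_j}|^2\le\tau_*\Im\av{\bm x,G(\lambda_j+\ii\tau_*)\bm x}$.

By \eqref{eq:op}, every pair satisfies
\[
\big|\av{\bm u_j,A\bm u_k}-\delta_{jk}c_A(z_2)\big|\le2R_A\,\tau^{-3/2}\,|\lambda_j-z_1|\,|\lambda_k-z_2| .
\]
The choice $E_1=\lambda_j$, $E_2=\lambda_k$, $\tau=\tau_*$ gives \eqref{eq:ETH1}. For $j=k$ it gives \eqref{eq:ETH3}, because $c_A(z_2)=\av{\Gamma(\lambda_j)A}+O(\kappa\theta^2)$ by \eqref{R1}. For \eqref{eq:ETH2}, put $\tau=|\lambda_j-\lambda_k|+\tau_*$. The claim is trivial if $\tau>\tau_0$. Otherwise take $z_1=z_2$ with real part $\lambda_j$. Both diagonal entries are then within $4R_A\sqrt\tau$ of $c_A(z_2)$.
\end{proof}

\section{Induction on scales: Proof of Theorem \ref{thm:reg}}\label{sec:induction}

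The proof consists of a global law and a step from one checkpoint to the next.

\begin{proposition}[Global law]\label{prop:global}
With probability at least $1-e^{-n^3/2}$, the matrix $H_{i_0}$ is $1$-regular.
\end{proposition}

We state the step in the generality needed for Theorem~\ref{thm:aval}. Between consecutive checkpoints $i<j$, all matrices act on $n'\le n$ qubits and the strings are uniform in $\mathcal P_{n'}$. Put $N'=2^{n'}$. The numbers $R_A$ may depend on the past, with $R_{-P}=R_P$. We assume
\begin{equation}\label{eq:general}
N'\max(t_j/4,\tau_*)\ge\eps^{-2},\qquad \E_P\big[R_P^2\,\mathbf 1(R_P>2R)\big]\le m^{-2},
\end{equation}
and any new string $P_l$ with $R_{P_l}>2R$ is replaced by zero. In the setting of Section~\ref{sec:main}, $N'=N$ and $R_P=R$. There \eqref{eq:general} is automatic and nothing is replaced.

\begin{proposition}[Flow step]\label{prop:step}
Let $i<j$ be consecutive checkpoints and condition on the strings up to index $i$. Assume \eqref{eq:general}, and let $H_i$ be $\gamma$-regular with $\gamma\le3/2$. Then $H_j$ is $(\gamma+\kappa^{-1})$-regular with conditional probability at least $1-e^{-n^3/2}$.
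\end{proposition}

There are $O(n)$ checkpoints and $\kappa\ge n^{10}$, so the two propositions imply Theorem~\ref{thm:reg}.

We use two standard inequalities. Let $Y_l$ be fixed Hermitian matrices of size at most $N$, and let $\xi_l$ be independent random signs or standard Gaussians. Then \cite{Tropp}
\begin{equation}\label{eq:tropp}
\mathbb P\Big(\Big\|\sum_l\xi_lY_l\Big\|\ge y\Big)\le2N\exp\Big(-\frac{y^2}{2\|\sum_lY_l^2\|}\Big).
\end{equation}
Next, consider a real martingale that starts at zero, has increments bounded by $a$, and has predictable quadratic variation at most $a^2$. By Freedman's inequality \cite{Freedman}, for $y\ge1$ it stays in $[-3ya,3ya]$ with probability at least $1-2e^{-y}$.

\subsection{Weighted norms}
We first convert regularity into a norm in which a single Pauli term is small.

\begin{lemma}\label{lem:weight}
Let $H_i$ be $2$-regular. Take a pair of scale $\tau$ and any $\sigma\ge\tau$, and put $\omega_a:=|H_i-E_a-\ii\varrho_a\sigma|^{-1/2}$. For $A\in\mathcal A$ and $B\in\mathcal B$,
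\[
\|\omega_1(A-c_A(z_2))\omega_2\|\le QR_A\sigma^{-1/2},\qquad \av{\omega_a^2B}\le Q,\qquad \|\omega_a\|^2\le\kappa/\sigma .
\]
\end{lemma}

\begin{proof}
The third bound is clear, and it implies the other two if $\sigma>\tau_0$. Let $\sigma\le\tau_0$. For $\tau\le s\le\tau_0$, let $G$ be the resolvent at $E_2+\ii\varrho_2s$ and $c^s$ the corresponding value of $c_A$. Then
\[
\partial_sc^s=\frac{\varrho_2\Re\av{G(A-c^s)G}}{\av{\Im G}}=O(\theta^2R_As^{-1/2})
\]
by \eqref{R1}--\eqref{R2}. Hence $|c^s-c_A(z_2)|\le R_A\sqrt s$. Put $\Pi_a^s:=\mathbf 1(|H_i-E_a|\le s)$. Using \eqref{eq:op} and \eqref{R1} at scale $s$, we get
\[
\|\Pi_1^s(A-c_A(z_2))\Pi_2^s\|\le QR_A\sqrt s,\qquad \av{\Pi_a^sB}\le Qs .
\]
For $s>\tau_0$ these bounds are trivial, even without the projections.

Split the spectrum around $E_a$ into a central interval of radius $\sigma$ and dyadic shells, merging all distances above $1$ into one piece. There are $O(n)$ pieces. On the piece at distance $s$ we have $\omega_a\le Qs^{-1/2}$. The block of $\omega_1(A-c_A(z_2))\omega_2$ between pieces $s$ and $s'$ thus has norm at most
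\[
QR_A\sqrt{\max(s,s')/(ss')}\le QR_A\sigma^{-1/2}.
\]
Each piece contributes at most $Q$ to $\av{\omega_a^2B}$. Summing proves the lemma.
\end{proof}

\begin{lemma}\label{lem:factor}
Let $\omega=\omega_a$ be as above, and let $\Phi$ be Hermitian with $\|\omega\Phi\omega\|\le1/2$. For non-real $\zeta$ with $|\zeta-E_a|\le3\sigma$,
\[
\|\omega^{-1}(H_i+\Phi-\zeta)^{-1}\omega^{-1}\|\lesssim\kappa\sigma/|\Im\zeta| .
\]
\end{lemma}

\begin{proof}
Let $G,G'$ be the resolvents of $H_i+\Phi$ at $\zeta$ and at $\zeta'=E_a+\ii\varrho_a\sigma$. Since $\omega(H_i-\zeta')\omega$ is unitary, $\|\omega^{-1}G'\omega^{-1}\|\le2$. Insert this into
\[
G=G'+(\zeta-\zeta')G'G'+(\zeta-\zeta')^2G'GG',
\]
and use $\|\omega\|^2\le\kappa/\sigma$ and $\|G\|\le1/|\Im\zeta|$.
\end{proof}

\subsection{A discrete It\^o formula}
Consider indices $i<l\le j$ and a number $\hat\tau>0$ such that
\[
\sum_{i<l\le j}J_l^2\le\hat\tau,\qquad J_l^2\le\eps^2\hat\tau,\qquad N'\hat\tau\ge\eps^{-2}.
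\]
For $a=1,2$, fix a number $|\mu_a|\le2$ and a matrix $\omega_a>0$ with $\|\omega_a\|^2\le Q/\hat\tau$. Fix also an odd map $P\mapsto P^{(a)}$ from $\mathcal P_{n'}$ to Hermitian matrices such that
\begin{equation}\label{eq:Pa}
\hat\tau\,\|\omega_aP^{(a)}\omega_a\|^2\le Q,\qquad \hat\tau\,\E\|\omega_a(P^{(a)}-P)\omega_a\|^2\le Q\eps^2 .
\end{equation}
Let the matrices $G_{a,l}=\omega_a\cG_{a,l}\omega_a$ and the numbers $\tau_l$ evolve by
\begin{equation}\label{eq:evol}
G_{a,l}^{-1}=G_{a,l-1}^{-1}+J_lP_l^{(a)}+J_l^2\mu_a,\qquad \tau_l=\tau_{l-1}-J_l^2 .
\end{equation}
For a function $F$ of $(G_1,G_2,\tau)$, let $\mathcal LF$ be the coefficient of $J^2$ in the Taylor expansion of
\[
\E_P\,F\big((G_1^{-1}+JP+J^2\mu_1)^{-1},\ (G_2^{-1}+JP+J^2\mu_2)^{-1},\ \tau-J^2\big).
\]
This definition uses $P$ itself, so $\mathcal LF$ can be computed from \eqref{eq:design}.

\begin{lemma}\label{lem:ito}
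Regard $F$ as a function of $(\cG_1,\cG_2,\tau/\hat\tau)$, with the operator norm on matrices. Suppose that, before some stopping time, $\|\cG_a\|\le Q$ and the first three real derivatives of $F$ are bounded by $Q$ within distance $1/Q$ of the current point. Then with probability at least $1-4e^{-n^3}$, up to and including the stopping time,
\[
F_l=F_i+\sum_{i<k\le l}J_k^2\,(\mathcal LF)_{k-1}+O(Q\eps).
\]
\end{lemma}

\begin{proof}
Put $u_l=J_l/\sqrt{\hat\tau}$, so that $u_l\le\eps$ and $\sum u_l^2\le1$. Let $Y_a=\sqrt{\hat\tau}\,\omega_aP_l\omega_a$ and $\hat Y_a=\sqrt{\hat\tau}\,\omega_aP_l^{(a)}\omega_a$. One step adds $u_l\hat Y_a+u_l^2\mu_a\hat\tau\omega_a^2$ to $\cG_a^{-1}$, and this has norm at most $Qu_l$. Taylor's formula gives
\[
F_l-F_{l-1}=u_l\,\ell(\hat Y)+u_l^2\,q(\hat Y)+O(Qu_l^3).
\]
Here $\ell$ is real-linear and $q$ is a quadratic form plus a constant. Both are determined by the past and have norm at most $Q$.

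By symmetry, $\E\ell(\hat Y)=0$. By \eqref{eq:Pa},
\[
\E q(\hat Y)=\E q(Y)+O(Q\eps)=\hat\tau\mathcal LF+O(Q\eps).
\]
The map $P_l\mapsto\ell(Y)$ extends to a linear functional on matrices of norm at most $Q\hat\tau^{-1/2}$. It is therefore of the form $\av{UP_l}$ with $\av{|U|}\le Q\hat\tau^{-1/2}$. Now \eqref{eq:design} gives $\E|\ell(Y)|^2\le Q/(N'\hat\tau)\le Q\eps^2$, and \eqref{eq:Pa} gives the same bound for $\ell(\hat Y)$.

So the martingale with increments $u_l\ell(\hat Y)+u_l^2(q(\hat Y)-\E q(\hat Y))$ has jumps at most $Q\eps$ and predictable variation at most $Q\eps^2$. Apply Freedman's inequality with $y=n^3$ to its real and imaginary parts. The other errors sum to $O(Q\eps)$.
\end{proof}

\subsection{Characteristic flow: Proof of Proposition \ref{prop:step}}
Put $\Delta=t_i-t_j$. Start from a pair $z_1,z_2$ at time $i$ whose scale $\hat\tau$ satisfies $\hat\tau-\Delta\ge\max(t_j/4,\tau_*)$. At first we restrict $E_1,E_2,\hat\tau$ to a net of mesh $N^{-100}$, including the pairs with $z_1=z_2$. All union bounds below involve $N^{O(1)}$ events, each of probability $O(e^{-n^3})$.

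\subsubsection*{Step 1: The characteristics}
The numbers $c_P(z_a)$ and the matrices $\mathring A$ are computed from $H_i$ and kept fixed until Step~4. Define
\begin{equation}\label{eq:char}
z_{a,l}:=z_a-(t_i-t_l)\mu_a+\sum_{i<k\le l}J_k\,c_{P_k}(z_a),\qquad G_{a,l}:=(H_l-z_{a,l})^{-1}.
\end{equation}
The last sum is real and follows the random displacement of the energy window. We have $\Im z_{a,l}=\varrho_a\tau_l$ with $\tau_l=\hat\tau-(t_i-t_l)$. The choice of checkpoints gives $\hat\tau/9\le\tau_l\le\hat\tau$, and \eqref{eq:J} gives $J_l^2\le5\hat\tau/m\le\eps^2\hat\tau$. The resolvents obey \eqref{eq:evol} with
\[
P^{(a)}:=(P-c_P(z_a))\,\mathbf 1(R_P\le2R).
\]

Take the weights of Lemma~\ref{lem:weight} with $\sigma=\Lambda\hat\tau$. That lemma gives $\|\omega_aP^{(a)}\omega_a\|\le Q_1\sigma^{-1/2}$, where the power $Q_1$ of $n$ does not depend on $\Lambda$. Choose $\Lambda=n^4Q_1^2$. By \eqref{eq:tropp}, we may assume that all partial sums of $\sum_lJ_l\omega_aP_l^{(a)}\omega_a$ have norm at most $1/2$. Lemma~\ref{lem:factor} then gives $\|\cG_{a,l}\|\le Q$ for all $l$.

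By \eqref{eq:design} and \eqref{eq:triv},
\begin{equation}\label{eq:cP}
\E\, c_P(z_a)^2\le Q/(N'^2\hat\tau).
\end{equation}
Hence the second expression in \eqref{eq:Pa} is at most $Q(N'\hat\tau)^{-2}+Q\,\E[R_P^2\mathbf 1(R_P>2R)]\le Q\eps^2$. Thus \eqref{eq:Pa} holds.

We drop the index $l$ and follow the functions $\av{G_1B}$ and
\[
S:=\hat\tau\av{G_1G_2},\qquad T:=\frac{\sqrt{\hat\tau}}{R_A}\av{G_1\mathring AG_2},\qquad \widetilde T:=\frac{\sqrt{\hat\tau}}{R_A}\av{G_1\mathring AG_2^*},\qquad \nu_p:=\tr|X|^p .
\]
Here $X$ and $\tr$ use the running scale $\tau=\tau_l$. At time $i$ we have $\av{\mathring A\Im G_2}=0$. The resolvent identity then gives $(z_1-\bar z_2)\widetilde T=(z_1-z_2)T$, so initially $|\widetilde T|\le|T|\le2\theta^2$.

Stop as soon as, for some starting pair and some $A$ or $B$, one of \eqref{R1}--\eqref{R3} fails with $\gamma=2$, or $|\widetilde T|>\theta$, or the bound on $\cG_a$ fails. To check the hypothesis of Lemma~\ref{lem:ito}, write
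\[
X=(\sqrt\tau\omega_1)\,\cG_1\,\Big(\frac{\sqrt\tau}{R_A}\omega_1\mathring A\omega_2\Big)\,\cG_2\,(\sqrt\tau\omega_2).
\]
By Lemma~\ref{lem:weight}, the middle factor has norm at most $Q$. The outer factors are bounded by $Q$ both in operator norm and in $\|\cdot\|_2$. So $X$ is a bilinear function of $(\cG_1,\cG_2)$ of norm at most $Q$, with values in any Schatten class. Before stopping, $\|X\|_p\le1$ for even $p\le2n$. On a $1/Q$-neighbourhood we therefore have $\|X\|_p\le1+1/p$, and H\"older's inequality bounds three derivatives of $\nu_p$ by $Q$. The same factorization treats $S,T,\widetilde T$. For $\av{G_1B}$ use $\av{\omega_1^2B}\le Q$. Thus Lemma~\ref{lem:ito} applies to all these functions.

\subsubsection*{Step 2: Traces with at most one observable}
Put $d_a=\av{G_a}-\mu_a$, so that $|d_a|\le2\theta^4$ before stopping. For a fixed matrix $Y$, \eqref{eq:design} gives
\begin{equation}\label{eq:L12}
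\begin{split}
\mathcal L\av{G_1Y}&=d_1\av{G_1^2Y},\\
\mathcal L\av{G_1YG_2}&=\av{G_1G_2}\av{G_1YG_2}+d_1\av{G_1^2YG_2}+d_2\av{G_1YG_2^2}.
\end{split}
\end{equation}
The second formula also holds with $G_2^*,\bar d_2$ in place of $G_2,d_2$. We estimate the right-hand sides by \eqref{R1}, \eqref{R2}, \eqref{eq:triv} and the inequalities
\[
|\av{G_1^2B}|\le\av{|G_1|^2B},\qquad |\tr(\tau G_aX)|\le\|\tau G_a\|_2\|X\|_2\le2 .
\]
Replacing $G_2$ by $G_2^*$ does not change the singular values of $X$. We obtain
\begin{gather*}
\hat\tau|\mathcal L\av{G_1}|\lesssim\theta^6,\qquad \hat\tau|\mathcal L\av{G_1B}|\lesssim\kappa^2\theta^4,\qquad \hat\tau|\mathcal LS|\lesssim\kappa\theta^4,\\
\hat\tau|\mathcal LT|\lesssim\theta^4,\qquad \hat\tau|\mathcal L\widetilde T|\lesssim|\widetilde T|+\theta^4 .
\end{gather*}
Recall that $\sum J_l^2\le\hat\tau$ and $\tau\le\hat\tau$. So \eqref{R1} and \eqref{R2} hold with constant $\gamma+\kappa^{-2}$ up to the stopping time. Gronwall's inequality gives
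\begin{equation}\label{eq:Ttilde}
|\widetilde T|\lesssim\theta^2 .
\end{equation}

\subsubsection*{Step 3: Schatten norms}
Put $V_a=JP+J^2\mu_a$. Apart from its normalization, $X$ changes to $(1+G_1V_1)^{-1}X(1+V_2G_2)^{-1}$. The cyclic word $(XX^*)^{p/2}$ has $p$ junctions between consecutive letters. At each junction $X^*X$ the change inserts the matrix
\[
(1+V_1^*G_1^*)^{-1}(1+G_1V_1)^{-1}=1-J(PG_1^*+G_1P)+J^2K_1+\dots,
\]
and at each junction $XX^*$ it inserts
\[
(1+V_2G_2)^{-1}(1+G_2^*V_2^*)^{-1}=1-J(PG_2+G_2^*P)+J^2K_2+\dots .
\]
By \eqref{eq:design}, $\E K_a=\av{|G_a|^2}+d_aG_a+\bar d_aG_a^*$. There are three kinds of contributions to $\tau\mathcal L\nu_p$.

First, $\nu_p$ contains the normalization $\tau^{3p/2-1}$. This contributes $-(3p/2-1)\nu_p$.

Second, the terms with one factor $K_a$ contribute $p(1+O(\kappa\theta^4))\nu_p$, by \eqref{eq:triv}.

Third, there are at most $2p^2$ terms with first-order insertions at two different junctions. By \eqref{eq:design}, $\E\tr(PUPU')=\tau\tr U\tr U'$. Each such term contains two extra resolvents, so it contributes
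\[
\tr(uW_kv)\,\tr(u'W_{p-k}v'),\qquad 1\le k\le p-1 .
\]
Here $W_k$ is an alternating product of $k$ letters $X,X^*$, and each of $u,v,u',v'$ is $1$, $\tau G_a$ or $\tau G_a^*$. We claim that every such trace is $O(\kappa^2\theta)$.

For $k\ge2$ this follows from H\"older's inequality and $\tr|X|^k\le2\theta$. For odd $k$, the latter bound holds by Cauchy--Schwarz from the two neighbouring even powers. For $k=1$, the displayed insertions show that the trace is, up to complex conjugation,
\[
\tr(uXv)\qquad\text{with}\quad u\in\{1,\tau G_1^*\},\quad v\in\{1,\tau G_2^*\}.
\]
Since $\tau G_a^*G_a=(G_a-G_a^*)/(2\ii\varrho_a)$ and the resolvents commute, this is a linear combination of $T,\widetilde T$ and their conjugates with coefficients $O(\kappa^2)$. The claim follows.

Adding the three contributions gives the closed inequality
\begin{equation}\label{eq:key}
\tau\mathcal L\nu_p\le-\Big(\frac p2-1\Big)\nu_p+Cn^2\kappa^4\theta^2 .
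\end{equation}
The first term is nonpositive, and the second is at most $\kappa^{-5}\theta$. So \eqref{R3} also holds with constant $\gamma+\kappa^{-2}$. Together with Step~2, this shows that the process is not stopped up to time $j$.

\subsubsection*{Step 4: Recentering and covering}
At time $j$ we must replace the fixed centering of $A$ by the one computed from $H_j$ at $z_{2,j}$. By \eqref{eq:Ttilde} for the starting pair $(z_2,z_2)$, the difference is
\[
\av{G_2\mathring AG_2^*}/\av{|G_2|^2}=O(\theta^2R_A\sqrt\tau).
\]
This changes $X$ by $O(\theta^2)\tau^2G_1G_2$. Hence $\tr X$ changes by $O(\theta^4)$, by \eqref{R2}. By \eqref{eq:triv}, $\nu_p$ changes by $O(n\kappa^2\theta^2)$. So \eqref{R1}--\eqref{R3} hold at the endpoints with constant $\gamma+2\kappa^{-2}$.

Finally, $|c_P|\le1$. By Hoeffding's inequality we may assume that the last sum in \eqref{eq:char} is at most $n^2\sqrt\Delta$ in modulus for $l=j$. This sum is $N^{10}$-Lipschitz in the starting parameters, since $\sum J_l\le\sqrt L\le N$. Thus, for every admissible $\hat\tau$, the continuous map $E_a\mapsto\Re z_{a,j}$ moves points by at most $3n^2\sqrt\Delta\le r_i-r_j$. By the intermediate value theorem, every pair at time $j$ is the endpoint of a pair at time $i$. It therefore lies within $N^{-80}$ of the endpoint of a pair in the net. All resolvents have norm at most $N$, so this displacement changes the quantities in \eqref{R1}--\eqref{R3} by less than $N^{-1}$. The proposition follows.\qed

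\subsection{Global law: Proof of Proposition \ref{prop:global}}
Put $t=t_{i_0}$. Fix $e\in\mathcal E$ and a point $z$ in
\[
\Omega_e:=\{z:\ |z-e|\le\theta^8,\ \Im z\ge\tau_0^2\}.
\]
Let $\mu=\av{M^t(z)}$. Then $\Im\mu\ge1/(2\kappa)$ by Lemma~\ref{lem:M}. Put $z_l=z+(t_l-t)\mu$ and $G_l=(H_l-z_l)^{-1}$ for $0\le l\le i_0$. By \eqref{eq:MDE}, $G_0=M^t(z)$.

We have $\|G_l\|\le Q$. So Lemma~\ref{lem:ito} applies to $\av{GB}$ with $\hat\tau=1$, $\omega_a=1$ and $P^{(a)}=P$. Let $d_l=\av{G_l}-\mu$. As long as $|d_l|\le\Im\mu$, \eqref{eq:L12} gives $|\mathcal Ld_l|\le2|d_l|\Im\mu/\Im z_l$. Gronwall's inequality yields $|d_l|\le Q\eps\,(\Im z_0/\Im z)^2\le Q\eps$, so the condition on $d_l$ never fails. Using \eqref{eq:L12} again,
\[
|\av{((H_{i_0}-z)^{-1}-M^t(z))B}|\le Q\eps .
\]
A net argument makes this uniform in $z\in\Omega_e$, $e\in\mathcal E$ and $B\in\mathcal B$.

Points of $\mathcal D_{i_0}(e)$ satisfy $|z-e|\le\theta^9$ and $\Im z\ge\tau_0/(12\kappa)$. So Lemma~\ref{lem:M} gives \eqref{R1}. Next, $\av{G_1G_2}$ is the difference quotient of $\av G$ at $z_1,z_2$. If $|z_1-z_2|\ge\theta^9$, it is $O(\theta^{-9})$. Otherwise the segment $[z_1,z_2]$ has distance at least $\tau_0^2$ from the complement of $\Omega_{e_1}$, and Cauchy's estimate and Lemma~\ref{lem:M} bound the quotient by $C\kappa^2+Q\eps$. Since $\tau\le2\theta^{20}$, the first bound in \eqref{R2} follows. The conditions on $X$ hold by \eqref{eq:auto}.\qed

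\section{Green function comparison: Proof of Theorem \ref{thm:sine}}\label{sec:sine}

Choose a checkpoint $i$ with $t:=t_i\in[4\tau_*,12\tau_*]$, and $e\in\mathcal E$ with $|E-e|\le\tau_0$. By Theorem~\ref{thm:reg} we may condition on a $2$-regular $H_i$. All estimates below are uniform in this matrix. Write $\rho=\rho(E)$. Lemma~\ref{lem:M} gives $\varrho_e=\pi\rho(1+o(1))$.

A GUE matrix with entry variance $1/N$ can be written as $V=N^{-1}\sum_P\xi_PP$. The sum is over unsigned strings and the $\xi_P$ are independent standard Gaussians. So $V$ has the same first two moments as a uniform signed string.

\begin{lemma}\label{lem:sine}
The eigenvalues of $H_i+\sqrt t\,V$, centered at $E$ and multiplied by $N\rho$, converge to the sine process.
\end{lemma}

The proof is in Appendix~\ref{app}. It remains to replace the strings $P_l$, $l>i$, by independent copies $V_l$ of $V$. We use Lindeberg's method, as in \cite{TaoVu,CDBBT}, but in the weighted norm.

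Let $\sigma=\Lambda t$, where $\Lambda$ is a sufficiently large power of $n$. Put $z=E+\ii\varrho_e\sigma$ and $\omega=|H_i-z|^{-1/2}$. For Hermitian $Y$ write $\mathring Y=Y-c_Y(z)$. By \eqref{eq:cP} at scale $\sigma$, both $\sum_{l>i}J_lc_{P_l}(z)$ and $\sum_{l>i}J_lc_{V_l}(z)$ have mean zero and variance at most $Q/(\Lambda N^2)=o(N^{-2})$. These scalar shifts do not affect the limiting point process. We may thus compare $\sum_{l>i}J_l\mathring P_l$ with $\sum_{l>i}J_l\mathring V_l$.

Lemma~\ref{lem:weight} gives $\|\omega\mathring P\omega\|\le QR_P\sigma^{-1/2}$. By \eqref{eq:tropp}, $\E\|\omega\mathring V\omega\|^3\le Q\sigma^{-3/2}$. Consider any hybrid sum $\Phi$ in which each term is $J_l\mathring P_l$, $J_l\mathring V_l$ or zero. Again by \eqref{eq:tropp}, $\|\omega\Phi\omega\|\le1/4$ except with probability $O(e^{-n^3})$.

Fix $0\le\phi\in C_c^\infty(\mathbb R)$ and put
\[
\Psi(\Phi):=\exp\big(-\Tr\phi(N\rho(H_i+\Phi-E))\big).
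\]
Let $\tilde\phi$ be a compactly supported extension of $\phi$ with $|\bar\partial\tilde\phi(\zeta)|\lesssim|\Im\zeta|^4$. The Helffer--Sj\"ostrand formula reads
\[
\Tr\phi(N\rho(H_i+\Phi-E))=\frac1{\pi\rho}\int\bar\partial\tilde\phi(\zeta)\,\Big\langle\Big(H_i+\Phi-E-\frac{\zeta}{N\rho}\Big)^{-1}\Big\rangle\,\dd^2\zeta .
\]
Let $Q'$ denote powers of $n$ that may depend on $\eps$ and $\Lambda$, but not on $m$. Note that $N\sigma\le Q'$. If $\|\omega\Phi\omega\|\le1/2$, then Lemma~\ref{lem:factor} writes the resolvent in the integrand as $\omega\cG\omega$ with $\|\cG\|\le Q'/|\Im\zeta|$. Also $\av{\omega^2}\le Q$. On this set, the first three derivatives of $\Psi$ with respect to $\omega\Phi\omega$ are therefore bounded by $Q'$.

Now replace the terms one at a time and expand to second order. The first two orders agree in expectation. If strings are discarded as in Section~\ref{sec:induction}, they agree up to a total error $Q'm^{-2}$, by \eqref{eq:general}. Since $0\le\Psi\le1$, the cubic remainder bound also holds when the increment has weighted norm above $1/4$. The expectation of $\Psi$ thus changes in total by at most
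\[
Q'\sum_{l>i}(J_l/\sqrt\sigma)^3+Q'm^{-2}+O(Le^{-n^3})\le Q'm^{-1/2}.
\]
This tends to zero if $m$ is a large enough power of $n$. The Laplace functionals therefore have the same limit as in Lemma~\ref{lem:sine}, which proves the theorem.\qed

\section{Growing the system: Proof of Theorem \ref{thm:aval}}

Divide \eqref{eq:chain} by $\lambda$. For large $C$ the fields then satisfy $\sum_x|h_x|\le\tau_0$. Order the strings by $k$. Their coefficients satisfy Assumption~\ref{ass} with $m/2$ in place of $m$, and the ends of the blocks $\{P_{k,i}\}_i$ serve as checkpoints. We choose $C'$ last.

We start with the bath alone. The quantities $\mathcal E$ and $\mu_e$ are those of $H_0=0$, so $\rho$ is the semicircle density. Qubit $x>b$ is \emph{attached}, together with its field, just before block $x$. At each time, $H_i$ is regarded as a matrix on the qubits attached so far. We add to $r_i$ the sum of $|h_x|$ over the qubits not yet attached.

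For large $C'$, the checkpoint $i_0$ precedes the first attachment. While $n'<n$ qubits are attached we have $N't_j\gtrsim(2\alpha^2)^b$. This gives the first condition in \eqref{eq:general}. In particular Proposition~\ref{prop:global} applies to the bath, with $R_P=R$ and $\mathcal B=\{\mathbf 1\}$.

Consider an attachment. Let $G$ be the resolvent just before it and $t$ the remaining variance. For an old string $P$ put
\begin{equation}\label{eq:beta}
\beta(P):=2\kappa\sup_{\Im z\ge t/(4\kappa)}\frac{|\av{G(z)P}|}{\sqrt{\Im z}},\qquad R_{P\otimes\sigma}:=R_P+\theta^{-3}\beta(P),
\end{equation}
where $\sigma$ is the identity or a Pauli matrix. Replace each $B\in\mathcal B$ by $B\otimes\mathbf 1$, and add $\mathbf 1+Z_x$ to $\mathcal B$. All targets are $\mu_e$.

\begin{lemma}\label{lem:attach}
Attaching a qubit preserves $\gamma$-regularity. Moreover, $\E_P\beta(P)^2\le QN'^{-2}t^{-3}$, where $N'$ is the old dimension.
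\end{lemma}

\begin{proof}
The new resolvent is $G'(z)=\bigoplus_{s=\pm1}G(z-sh_x)$, and the points $z\mp h_x$ lie in the old domain. So the traces in \eqref{R1} and the first trace in \eqref{R2} are averages of old ones. For the new test matrix, $\av{G'(z)(\mathbf 1+Z_x)}=\av{G(z-h_x)}$.

Let $X'$ be the new matrix $X$ for $A=P\otimes\sigma$. Let $X''$ be the $2\times2$ block matrix whose $(s,s')$ block is $\sigma_{ss'}$ times the old $X$ for $P$ and the pair $(z_1-sh_x,z_2-s'h_x)$. Each row and column of $\sigma$ has exactly one nonzero entry, of modulus one. Hence $X''$ satisfies the bounds on $X$ in \eqref{R2}--\eqref{R3}.

By \eqref{R1}, all old and new centering constants involved are at most $\beta(P)\sqrt\tau$ in modulus. Therefore
\[
R_{P\otimes\sigma}X'=R_PX''+\tau^2G_1'YG_2',\qquad \|Y\|\le2\beta(P).
\]
By \eqref{eq:triv} and \eqref{eq:beta}, $X'$ is a convex combination of $X''$ and a matrix all of whose Schatten norms are at most $4\kappa^2\theta^3\le\theta^2$. So $X'$ satisfies the same bounds.

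For the second claim, subharmonicity on discs of radius $\Im z/2$ gives
\[
\beta(P)^2\lesssim\kappa^2\int_{\Im w\ge t/(8\kappa)}\frac{|\av{G(w)P}|^2}{(\Im w)^3}\,\dd^2w .
\]
Now use \eqref{eq:design} and $\int\av{|G(E+\ii y)|^2}\,\dd E=\pi/y$.
\end{proof}

When qubit $x$ is attached, $N'=2^{x-1}$ and $t\gtrsim\alpha^{2x}$. The restriction of a uniform string to the first qubits is uniform. Hence, at every checkpoint,
\[
\big(\E_P(R_P-R)^2\big)^{1/2}\le Q\sum_{x>b}(2\alpha^3)^{-x}\le\frac1{2m}
\]
for large $C'$, because $\alpha>2^{-1/3}$. This gives the second condition in \eqref{eq:general}. It also shows that the probability of ever discarding a string is at most $Lm^{-2}=O(n/m)$.

We can therefore alternate Proposition~\ref{prop:step} and Lemma~\ref{lem:attach}. After the last attachment, $t\gtrsim\alpha^{2n}$. At that time we add $A$ and the $Z_x$ to $\mathcal A$ as further observables, with the constant $2\theta^{-3}t^{-1/2}\le Q\alpha^{-n}$ in the role of $R_A$. This is allowed by \eqref{eq:auto}. Continuing the induction, we find that $H$ is $2$-regular with probability $1-O(n/m)$.

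The proof in Section~\ref{sec:bounds} now gives the two ETH bounds. It also shows that $\av{\bm u_j,Z_x\bm u_j}$ is within $Q\alpha^{-n}\sqrt{\tau_*}$ of a value of $c_{Z_x}$. That value is $O(\kappa\theta^2)$, by \eqref{R1} for $B=\mathbf 1+Z_x$. Finally, $\alpha^{2n}\gg\tau_*$, so all qubits are attached before the checkpoint used in Section~\ref{sec:sine}. That section gives the sine process.\qed

\appendix

\section{A short Gaussian convolution: Proof of Lemma \ref{lem:sine}}\label{app}

We use the saddle point method of \cite{Johansson,EPRSY}. We include the details because here $Nt$ is only a power of $\log N$.

Put $s=t/N$. By \cite{BH,Johansson}, the eigenvalues of $H_i+\sqrt t\,V$ form a determinantal process with kernel
\[
\mathcal K(x,y)=\frac1{(2\pi\ii)^2s}\oint\dd z\int\dd w\;\frac{e^{((w-y)^2-(z-x)^2)/2s}}{w-z}\,\frac{\det(w-H_i)}{\det(z-H_i)} .
\]
The $z$-contour surrounds the spectrum of $H_i$ counterclockwise. The $w$-contour is an upward vertical line to its right. Define
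\[
g(w):=\av{(H_i-w)^{-1}},\qquad f(w):=\frac{(w-E)^2}{2t}+\av{\log(w-H_i)},\qquad\text{so that}\quad f'(w)=\frac{w-E}t-g(w).
\]
By \eqref{R1}, the map $w\mapsto E+tg(w)$ sends the closed disc of radius $t\varrho_e/2$ about $E+t\mu_e$ into itself. It thus has a fixed point $w_*=x_*+\ii y_*$. This point satisfies $f'(w_*)=0$ and $y_*=\pi\rho t(1+o(1))$.

By \eqref{R2}, $t|g'|\le8\theta^2$ on $\mathcal D_i(e)$. For $\Im w\ge\varrho_e\tau_0$ we trivially have $t|g'|\le Qt$. On both sets,
\begin{equation}\label{eq:f2}
f''=t^{-1}(1+o(1)).
\end{equation}

Deform the $z$-contour into the two rays from $w_*$ in the directions $e^{\ii\pi/6}$ and $e^{5\ii\pi/6}$, together with their complex conjugates. Move the $w$-contour to $\Re w=x_*$. Divide the kernel by $\exp(((x_*-y)^2-(x_*-x)^2)/2s)$, which does not change the process. The residue at $w=z$ contributes
\begin{equation}\label{eq:res}
\frac1{2\pi s}\int_{-y_*}^{y_*}e^{\ii v(x-y)/s}\,\dd v=\frac{\sin(y_*(x-y)/s)}{\pi(x-y)},\qquad \frac{y_*}s=\pi N\rho\,(1+o(1)).
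\end{equation}
For $x,y=E+O(1/(N\rho))$, the remaining double integral is at most
\begin{equation}\label{eq:rem}
\frac Cs\iint\exp\Big(N\Re(f(w)-f(z))+\frac{C|\Re z-x_*|}{\rho t}\Big)\frac{|\dd z||\dd w|}{|w-z|}.
\end{equation}
By symmetry it suffices to consider $z,w$ in the upper half plane. There $|w-z|\gtrsim|w-w_*|+|z-w_*|$.

On the rays, \eqref{eq:f2} gives $\Re(f(z)-f(w_*))\ge c|z-w_*|^2/t$. On the vertical line, for $\Im w\ge y_*/2$, it gives $\Re(f(w)-f(w_*))\le-c|w-w_*|^2/t$. The last bound extends to $0\le\Im w\le y_*/2$ with a smaller $c$. Indeed,
\[
\partial_v\Re f(x_*+\ii v)=v\big(\av{|H_i-x_*-\ii v|^{-2}}-t^{-1}\big),
\]
and the bracket is decreasing in $v>0$ and vanishes at $v=y_*$.

Now rescale $z-w_*$ and $w-w_*$ by $\sqrt s$. Since $\rho\sqrt{Nt}\ge\rho/\eps\to\infty$, the linear term in the exponent of \eqref{eq:rem} is negligible. So \eqref{eq:rem} is $O(s^{-1/2})=o(N\rho)$. By \eqref{eq:res}, the rescaled kernel converges locally uniformly to the sine kernel. This implies convergence of the determinantal processes.\qed

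\end{document}
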